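\documentclass{article}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dr}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\vPhi}{\vec{\Phi}}
\newcommand{\vPsi}{\vec{\Psi}}
\newcommand{\vII}{\vec{\mathrm{I\!I}}}
\newcommand{\vH}{\vec{H}}
\newcommand{\vY}{\vec{Y}}

\title{Bi-Lipschitz and harmonic coordinates for weak immersions\\ with second fundamental form in $L^n$}
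\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every complete weak immersion of $\R^n$ into $\R^d$, $n\geq3$, with second fundamental form in $L^n$ has global bi-Lipschitz coordinates. The distortion is uniformly bounded on the class $\int|\vII|^n\leq\gamma$ if and only if $\gamma<2n^{n/2}|\s^n|$. If the mean curvature is small in $L^n$, the metric can be made continuous and close to the Euclidean one. If in addition the mean curvature lies in $L^{(n,2)}$, there are bi-Lipschitz harmonic coordinates, and the Lorentz exponent $2$ is optimal. This strengthens a theorem of Martino--Rivière, who assume that $n$ is even and that $\vII$ is small in $W^{\frac n2-1,2}$, and extends Toro's parametrization of $W^{2,2}$ graphs to $W^{2,n}$ graphs in every dimension.
\end{abstract}

\section{Introduction}

The second fundamental form $\vII$ of an immersion $\vPhi\colon\Sigma^n\to\R^d$ does not see the parametrization. To turn a bound on $\vII$ into a bound on $\vPhi$, one has to find coordinates in which the induced metric $g_{\vPhi}$ is comparable to the Euclidean one. The basic scale-invariant bound is the one on
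\[
E(\vPhi):=\int_\Sigma|\vII|^n\,d\mathrm{vol}_{g_{\vPhi}} .
\]

In dimension $n=2$ this bound is enough. Toro \cite{T94} constructed bi-Lipschitz parametrizations of surfaces with $\vII\in L^2$. Müller--\v Sverák \cite{MS} showed that conformal parametrizations have this property, and Hélein \cite{He} gave a proof by moving frames. More recently, Bi--Zhou \cite{BZ} replaced the smallness of $\vII$ by that of the mean curvature $\vH=\frac1n\operatorname{tr}\vII$, for varifolds with area ratio close to one.

In dimensions $n\geq3$, the bi-Lipschitz results we know of need more. If $\vII\in L^p$ with $p>n$, the immersion is locally a graph \cite{La,Br}. Semmes \cite{Se} obtained bi-Hölder parametrizations when the Gauss map is small in $BMO$. Toro \cite{T95} and David--Toro \cite{DT} obtained bi-Lipschitz ones when the flatness of the submanifold is square summable over scales at every point, which $\vII\in L^n$ does not guarantee. The closest result to ours is due to Martino--Rivière \cite[Theorem 1.1]{MR1}. For $n$ even, they construct bi-Lipschitz harmonic coordinates with continuous metric for immersions of $\R^n$ such that
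\[
\mathcal E_n(\vPhi):=\sum_{i=0}^{n/2-1}\int|\nabla^i\vII|^{\frac n{i+1}}\,d\mathrm{vol}_{g_{\vPhi}}
\]
is small, with the bound $\|g_{ij}-\delta_{ij}\|_{L^\infty}\leq C\mathcal E_n(\vPhi)$. What their argument uses is the smallness of $\vII$ in the Lorentz space $L^{(n,2)}\subsetneq L^n$. These coordinates underlie the compactness theory of \cite{MR2} and the regularity theory of \cite{Lan}. The case $\vII\in L^n$ is described as open in the introduction of \cite{MR2}. We treat it here, in the following class.

\begin{defi}
Let $(\Sigma^n,h)$ be a complete connected Riemannian manifold without boundary. A map $\vPhi\in W^{2,n}_{\loc}(\Sigma;\R^d)$ is a \emph{weak immersion} if $c_{\vPhi}^{-1}h\leq g_{\vPhi}\leq c_{\vPhi}h$ a.e.\ for some $c_{\vPhi}\geq1$. By \emph{coordinates} we mean a bi-Lipschitz homeomorphism $z\colon\R^n\to(\Sigma,h)$. They are \emph{harmonic} if the components of $z^{-1}$ are weakly $g_{\vPhi}$-harmonic. The \emph{distortion} of $\vPhi$ is
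\[
\mathcal D(\vPhi):=\inf_z\big\|\log g_{\vPhi\circ z}\big\|_{L^\infty(\R^n)}\in[0,+\infty],
\]
where $\log$ is the matrix logarithm and the infimum runs over all coordinates.
\end{defi}

Every complete smooth immersion is a weak immersion, with $h=g_{\vPhi}$. When $\Sigma=\R^n$, the metric $h$ need not be the Euclidean one. No estimate below depends on $h$ or $c_{\vPhi}$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $d>n\geq3$. There exist $\eps_*,C_*>0$ depending only on $n$ and $d$ with the following property. Let $\vPhi\colon\R^n\to\R^d$ be a weak immersion such that $E(\vPhi)<+\infty$ and $\|\vH\|_{L^n}\leq\eps_*$.
\begin{enumerate}
\item There are coordinates $z$ such that $\vPsi=\vPhi\circ z$ lies in $W^{2,n}_{\loc}$, the metric $g_{\vPsi}$ is continuous, and
\[
\big\|(g_{\vPsi})_{ij}-\delta_{ij}\big\|_{L^\infty}+\big\|\nabla(g_{\vPsi})_{ij}\big\|_{L^n}\leq C_*\|\vH\|_{L^n}^2,\qquad\|\nabla^2\vPsi\|_{L^n}\leq C_*\|\vH\|_{L^n}.
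\]
Moreover, $\vPsi\colon\R^n\to\R^d$ is a $(1+C_*\|\vH\|_{L^n}^2)$-bi-Lipschitz embedding.
\item If $\vH\in L^{(n,2)}$, there are harmonic coordinates $z$ such that $g_{\vPhi\circ z}$ is continuous and
\[
\big\|\log g_{\vPhi\circ z}\big\|_{L^\infty}\leq C_*\|\vH\|_{L^{(n,2)}}^2 .
\]
\end{enumerate}
If $\|\vII\|_{L^n}\leq\eps_*$, the same conclusions hold for a weak immersion of any manifold $\Sigma^n$.
\end{theorem}

This contains \cite[Theorem 1.1]{MR1} for $n\geq4$. Indeed, $E\leq\mathcal E_n$, and the Lorentz--Sobolev inequalities in the coordinates of item 1 give $\|\vH\|^2_{L^{(n,2)}}\leq C\mathcal E_n$. In item 2 the $L^{(n,2)}$ norm need not be small. It cannot be replaced by a weaker Lorentz norm, so the coordinates of item 1 cannot in general be harmonic.

\begin{proposition}\label{pr:counter}
Let $n\geq3$, $q>2$ and $\eps>0$. There is a smooth entire Lipschitz graph in $\R^{n+1}$ with $\|\vII\|_{L^n}+\|\vII\|_{L^{(n,q)}}\leq\eps$ on which every Lipschitz harmonic function is constant.
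\end{proposition}

For bi-Lipschitz coordinates no smallness is needed, and we find the exact range of energies in which the estimate is uniform. Let $\Theta_n:=n^{n/2}|\s^n|$ be the energy of a round sphere.

\begin{theorem}\label{th:threshold}
Let $d>n\geq3$ and let $\vPhi\colon\R^n\to\R^d$ be a weak immersion.
\begin{enumerate}
\item If $E(\vPhi)<+\infty$, then $\mathcal D(\vPhi)<+\infty$.
\item If $E(\vPhi)\leq\gamma<2\Theta_n$, then $\mathcal D(\vPhi)\leq C(n,d,\gamma)\,E(\vPhi)^{2/n}$.
\end{enumerate}
The distortion is unbounded on the set of weak immersions of $\R^n$ into $\R^d$ with $E<2\Theta_n$.
\end{theorem}

Both theorems rest on an estimate that holds in a larger space than $L^n$. For $U\subset\Sigma$, define the Morrey norm
\[
\|\vII\|_{M^p(U)}:=\sup_{B\subset U}\ \mathrm{vol}(B)^{\frac1n-\frac1p}\|\vII\|_{L^p(B)},
\]
where $B$ runs over geodesic balls. For $p<n$ it is bounded by $C\|\vII\|_{L^{(n,\infty)}(U)}$.

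\begin{theorem}\label{th:Morrey}
Let $d>n\geq2$ and $n-1<p\leq n$. There exist $\eps_0,C_0>0$ depending only on $n,d,p$ with the following property. If $\vPhi\colon\Sigma^n\to\R^d$ is a complete connected smooth immersion with $\eps:=\|\vII\|_{M^p(\Sigma)}\leq\eps_0$, then there are coordinates $z$ such that $\vPhi\circ z\colon\R^n\to\R^d$ is a $(1+C_0\eps^2)$-bi-Lipschitz embedding.
\end{theorem}

\begin{corollary}\label{cor:graph}
Let $n\geq2$. The graph in $\R^{n+1}$ of a function $u\in W^{2,n}_{\loc}(\R^n)$ is locally bi-Lipschitz equivalent to $\R^n$. If $\|\nabla^2u\|_{L^n}\leq\eps(n)$, it is a $(1+C\|\nabla^2u\|_{L^n}^2)$-bi-Lipschitz image of $\R^n$.
\end{corollary}

As in \cite{He,MR1}, we look for coordinates $y^i$ whose differentials are close to an orthonormal coframe $\omega^i$; see also Heinonen--Keith \cite{HK}. In \cite{MR1}, $y^i$ solves a linear elliptic equation, and a uniform bound on $dy^i-\omega^i$ then requires $d\omega^i\in L^{(n,1)}$. We use no equation. A function $y$ with $|dy-\omega|\leq\kappa$ exists as soon as
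\begin{equation}\label{eq:circ}
\Big|\int_\gamma\omega\Big|\leq\kappa\,\mathrm{length}(\gamma)\qquad\text{for every closed curve }\gamma .
\end{equation}
In $\R^n$, this holds with $\kappa=C\|\nabla\omega\|_{L^n}$ by an inequality of Bourgain--Brezis--Mironescu \cite{BBM}. We prove \eqref{eq:circ} directly on $\Sigma$, before any global chart is known. The coframe comes from averaging the Gauss map, as in \cite{Se}, and transporting a basis from large to small scales by Kato's equation \cite{Ka}. The reduction to curves with linear length growth is a variant of the surgery lemma of Hernandez--Spector \cite{HS,CGHS}. Once a chart is available, a theorem of Bourgain--Brezis \cite{BB} makes the metric continuous.

For Theorem \ref{th:threshold}, we remove the regions of curvature concentration one at a time and bound the energy of a neck by the method of Chern--Lashof \cite{CL}. That method, and the simple connectedness of spherical slices, are used in a related way in \cite{MR2}. For minimal submanifolds, Zhou \cite{Zh} derives sharp lower bounds on $E$ from Morse theory relative to the ends.

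We do not prove an intrinsic analogue for metrics with Riemann tensor in $L^{n/2}$, and we do not know whether Theorem \ref{th:Morrey} holds for $p\leq n-1$. Continuity of the metric is not claimed in Theorem \ref{th:threshold}.

\subsubsection*{Organization of the paper.}
Section \ref{sec:prelim} collects the tools. In Section \ref{sec:Morrey}, we prove Theorem \ref{th:Morrey} and Corollary \ref{cor:graph}. In Section \ref{sec:small}, we prove Theorem \ref{th:main} when $\vII$ is small in $L^n$. In Section \ref{sec:large}, we prove the two estimates of Theorem \ref{th:threshold}. In Section \ref{sec:mean}, we complete the proof of Theorem \ref{th:main}. Section \ref{sec:examples} contains the examples.

\section{Analytic and geometric preliminaries}\label{sec:prelim}

\emph{Notations:}
\begin{enumerate}
\item Unless otherwise stated, constants depend only on $n$ and $d$, and on $p$ in Section \ref{sec:Morrey}.
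\item We write $g=g_{\vPhi}$ and $\mu=\mathrm{vol}_g$. The distance $\dist$, the balls $B(x,r)$ and all norms on $\Sigma$ refer to $g$. Euclidean balls of $\R^n$ centred at the origin are denoted $\B_r$. We set $E(\vPhi;U)=\int_U|\vII|^nd\mu$.
\item $P(x)$ is the orthogonal projection of $\R^d$ onto the tangent space at $x$, so that $|dP|^2=2|\vII|^2$.
\end{enumerate}

\subsection{Lorentz spaces and two quoted theorems}

Let $n\geq3$ and $1\leq q\leq\infty$. We use the following standard facts on $\R^n$; see \cite{BS,ON}. The Riesz transforms are bounded on $L^{(n,q)}$. The Riesz potential $I_1f=|x|^{1-n}*f$ satisfies
\begin{equation}\label{eq:Riesz}
\|I_1(f_1f_2)\|_{L^{(n,q)}}\leq C\|f_1\|_{L^n}\|f_2\|_{L^{(n,q)}},\qquad\|I_1(f^2)\|_{L^{(n,1)}}\leq C\|f\|^2_{L^{(n,2)}} .
\end{equation}
If $\nabla f\in L^{(n,1)}$, then $f$ is continuous, has a limit $f_\infty$ at infinity, and $\|f-f_\infty\|_{L^\infty}\leq C\|\nabla f\|_{L^{(n,1)}}$.

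\begin{theorem}[Bourgain--Brezis {\cite[Theorem 5]{BB}}]\label{th:BB}
For every closed $2$-form $F\in L^n(\R^n)$, there is a $1$-form $\beta$ with $d\beta=F$ and $\|\beta\|_{L^\infty}+\|\nabla\beta\|_{L^n}\leq C(n)\|F\|_{L^n}$.
\end{theorem}

\begin{theorem}[Bi-Lipschitz Schoenflies theorem \cite{TV,Lu}]\label{th:Sch}
Let $f\colon\overline\B_2\setminus\B_1\to\R^n$ be an $L$-bi-Lipschitz embedding such that $f(\dr\B_1)$ lies in the bounded component $G$ of $\R^n\setminus f(\dr\B_2)$. Then $f|_{\dr\B_2}$ extends to an $L'$-bi-Lipschitz homeomorphism $\overline\B_2\to\overline G$, where $L'$ depends only on $n$ and $L$.
\end{theorem}

\subsection{Approximation and moving frames}

The following mollification argument is standard for maps with gradient in $VMO$.

\begin{lemma}\label{lm:approx}
Let $\vPhi$ be a weak immersion with $E(\vPhi)<+\infty$. There are smooth immersions $\vPhi_k\to\vPhi$ in $W^{2,n}_{\loc}$ such that $(2c_{\vPhi})^{-1}h\leq g_k\leq2c_{\vPhi}h$, and such that $|\vII_k|^n\mu_k\to|\vII|^n\mu$ and $|\vH_k|^n\mu_k\to|\vH|^n\mu$ in total variation on $\Sigma$.
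\end{lemma}

\begin{proof}
Let $\phi$ be a radial mollifier and $\sigma>0$ a small smooth function. Set
\[
\vPhi_\sigma(x)=\int_{T_x\Sigma}\phi(v)\,\vPhi\big(\exp^h_x(\sigma(x)v)\big)\,dv.
\]
In a local frame, the maps $x\mapsto\exp^h_x(\sigma(x)v)$ tend to the identity in $C^2$ as $\sigma\to0$ in $C^2$. Hence $\vPhi_\sigma\to\vPhi$ locally in $W^{2,n}$. Up to an error which is locally uniformly $o(1)$, $d\vPhi_\sigma(x)$ is an average of $d\vPhi$ over a ball of radius $\sigma(x)$. By the Poincaré inequality, the mean oscillation of $d\vPhi$ on this ball is $o(1)$. So $d\vPhi_\sigma(x)$ is $o(1)$-close to the values of $d\vPhi$ on a nearby set of positive measure, which gives the bounds on the metric. The curvature measures then converge locally by dominated convergence. Finally, take a locally finite cover by compact sets $K_j$, and choose $\sigma$ so small in $C^2$ near $K_j$ that the errors on $K_j$ are at most $2^{-j}/k$.
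\end{proof}

A \emph{tangent frame} is an orthonormal family $e_1,\dots,e_n\in W^{1,n}_{\loc}(\Sigma;\R^d)$ with $Pe_i=e_i$. We set $\omega^i=e_i\cdot d\vPhi$, $\omega^i_j=e_i\cdot de_j$ and $\Omega=(\omega^i_j)$. Then $g=\sum\omega^i\otimes\omega^i$ and
\begin{equation}\label{eq:structure}
|de_i|\leq C(|\vII|+|\Omega|),\qquad|d\omega^i|+|d^{*_g}\omega^i|\leq C|\Omega| .
\end{equation}
Indeed, $de_j=\sum_i\omega^i_je_i+(dP)e_j$ and $d\omega^i=-\sum_j\omega^i_j\wedge\omega^j$. Testing $\Delta_g\vPhi=n\vH$ with multiples of $e_j$ gives $d^{*_g}\omega^j=-\sum_i\langle\omega^i_j,\omega^i\rangle_g$.

The entries of $P$ are $P^{ab}=\langle d\Phi^a,d\Phi^b\rangle_g$. The Bochner formula and the Gauss equation give
\begin{equation}\label{eq:Gauss}
\Delta_gP^{ab}=n\di_g\big(H^a\nabla\Phi^b+H^b\nabla\Phi^a\big)+Q^{ab},\qquad|Q|\leq C|\vII|^2 .
\end{equation}
By Lemma \ref{lm:approx}, these identities hold weakly for weak immersions of finite energy. They are preserved by bi-Lipschitz changes of variables.

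\section{Immersions with small Morrey norm}\label{sec:Morrey}

In this section, $\vPhi$ is smooth and complete, $n\geq2$ and $n-1<p\leq n$. We prove the following local form of Theorem \ref{th:Morrey}.

\begin{proposition}\label{pr:local}
There exist $\eps_0,c_0,C>0$ such that the following holds. Assume that $\|\vII\|_{M^p(B(x_0,R))}\leq\eps$ with $0<\eps\leq\eps_0$, and let $r=c_0R$. Then there are a smooth embedding $z\colon\B_{2r}\to B(x_0,R)$ with $z(0)=x_0$, and a Lipschitz tangent frame of $\vPsi=\vPhi\circ z$, such that
\begin{align}
&|\dr_j\vPsi-e_j|\leq C\eps^2,\qquad\big||\vPsi(\xi)-\vPsi(\xi')|-|\xi-\xi'|\big|\leq C\eps^2|\xi-\xi'|&&\text{on }\B_{2r},\label{eq:bilip}\\
&|\Omega|\leq C\eps^2r^{-1}+C\,I_1\big(\mathbf 1_{\B_{2r}}|\vII|^2\circ z\big)&&\text{on }\B_r.\label{eq:conn}
\end{align}
\end{proposition}

We first prove it under an a priori assumption on the geometry, which a continuity argument then removes.

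\subsection{A priori estimates}

We say that $B(x_0,R)$ is \emph{$\Lambda$-regular} if for all $x\in B(x_0,R)$, $0<t\leq R$ and smooth $f$,
\[
\Lambda^{-1}t^n\leq\mu(B(x,t))\leq\mu(B(x,4t))\leq\Lambda t^n,\qquad\int_{B(x,t)}\Big|f-\fint_{B(x,t)}f\Big|\,d\mu\leq\Lambda t\int_{B(x,4t)}|df|\,d\mu .
\]

\begin{lemma}\label{lm:apriori}
If $B(x_0,R)$ is $\Lambda$-regular and $\|\vII\|_{M^p(B(x_0,5R))}\leq\eps$ with $0<\eps\leq\eps(\Lambda)$, then the conclusion of Proposition \ref{pr:local} holds with $r=R/800$ and $C=C(\Lambda)$.
\end{lemma}

\begin{proof}
By scaling, let $R=100$. Constants may depend on $\Lambda$. For $x\in U:=B(x_0,10)$ and $0<t\leq30$, put
\[
a(x,t)=t^{-n}\int_{B(x,8t)}|\vII|\,d\mu .
\]
By Hölder's inequality, $a\leq C\eps/t$. Since $\vPhi$ is smooth, $a$ is also bounded.

\begin{claim}
For $0\leq t\leq30$, there are orthogonal projections $P_t(x)$ of rank $n$ with $P_0=P$, and orthonormal bases $e_i(x,t)$ of their ranges, locally Lipschitz on $U\times[0,30]$, such that $P_t\,\dr_te_i=0$ and
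\begin{equation}\label{eq:frame}
|\dr_te_i|+|\dr_tP_t|+|dP_t|\leq Ca,\qquad|e_i\cdot de_j|(x,t)\leq C\int_t^{30}a(x,s)^2\,ds .
\end{equation}
\end{claim}

\begin{proof}
Let $\phi\geq0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $Q_t(x)$ be the average of $P$ over $B(x_0,20)$ with respect to the weight $\phi(\dist(x,\cdot)/t)\,\mu$. This weight has mass at least $\mu(B(x,t/3))\geq ct^n$. The first derivatives in $(x,t)$ of the normalized kernel are bounded by $Ct^{-n-1}$, are supported in $B(x,2t)$ and have integral zero. By the Poincaré inequality, $|\dr_tQ_t|+|dQ_t|\leq Ca$, and $Q_t(x)$ lies within $Cta\leq C\eps$ of the compact manifold of orthogonal projections of rank $n$. Let $P_t(x)$ be the nearest point of this manifold. Then $P_t\to P$ as $t\to0$, and $P_{30}$ is constant.

Take a constant orthonormal basis of the range of $P_{30}$ and solve $\dr_te_i=(\dr_tP_t)e_i$ backwards from $t=30$. Since $P_t(\dr_tP_t)P_t=0$, the $e_i$ remain an orthonormal basis of the range of $P_t$, and $P_t\dr_te_i=0$. For $t>0$, both $e_i$ and $\dr_te_i$ are locally Lipschitz in $x$. Differentiating $e_i\cdot\dr_te_j=0$ in $x$, we get
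\[
\dr_t(e_i\cdot de_j)=\dr_te_i\cdot de_j-de_i\cdot\dr_te_j=\dr_te_i\cdot(dP_t)e_j-(dP_t)e_i\cdot\dr_te_j .
\]
The right-hand side is bounded by $Ca^2$, which proves \eqref{eq:frame} for $t>0$. As $a$ is bounded, the Lipschitz bounds are uniform in $t$, and everything extends to $t=0$.
\end{proof}

We use the tangent frame $e_i=e_i(\cdot,0)$ and its coframe $\omega^i$. All curves below are piecewise geodesic, and $|\gamma|$ denotes length. We call a curve \emph{thin} if, for every $s>0$, it spends length at most $18s$ in each ball of radius $s$. Minimizing geodesics are thin.

\begin{claim}\label{cl:thin}
If $\gamma\subset U$ is thin and $\ell=|\gamma|\leq10$, there are constant orthonormal vectors $\bar e_i\in\R^d$ such that
\[
\int_\gamma|\omega^i-\bar e_i\cdot d\vPhi|\,ds\leq C\eps^2\ell .
\]
In particular, $|\int_\gamma\omega^i|\leq C\eps^2\ell$ if $\gamma$ is closed.
\end{claim}

\begin{proof}
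Let $\bar e_i=e_i(\gamma(0),\ell)$, $\bar P=P_\ell(\gamma(0))$ and $J(x)=\int_0^\ell a(x,t)\,dt$. The integrand equals $|P(e_i-\bar e_i)|$. For $t\leq\ell$ we have $|P-P_t|\leq CJ$, so $|P\dr_te_i|=|(P-P_t)\dr_te_i|\leq CJa$. Hence
\[
\big|P\big(e_i-e_i(\cdot,\ell)\big)\big|\leq CJ^2 .
\]
At the level $t=\ell$, \eqref{eq:frame} gives $|dP_\ell|+|de_i|\leq C\eps/\ell$ and $|P_\ell\,de_i|\leq C\eps^2/\ell$. Thus $|P_\ell-\bar P|\leq C\eps$ and $|\bar P\,de_i|\leq C\eps^2/\ell$ in a neighbourhood of $\gamma$. Integrating along $\gamma$, we obtain $|e_i(\cdot,\ell)-\bar e_i|\leq C\eps$ and $|\bar P(e_i(\cdot,\ell)-\bar e_i)|\leq C\eps^2$. Since $|P-\bar P|\leq C(J+\eps)$ on $\gamma$, we conclude that
\[
|P(e_i-\bar e_i)|\leq C(\eps^2+J^2)\qquad\text{on }\gamma .
\]
It remains to estimate $J$. For $t\leq\ell$, Hölder's inequality, Fubini's theorem and the thinness of $\gamma$ give
\[
\int_\gamma a(\cdot,t)^p\,ds\leq Ct^{1-n}\int_{B(\gamma(0),9\ell)}|\vII|^p\,d\mu\leq C\eps^pt^{1-n}\ell^{n-p}.
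\]
Together with $ta\leq C\eps$, this yields $\fint_\gamma(ta)^{2p}\,ds\leq C\eps^{2p}(t/\ell)^{p+1-n}$. Since $p>n-1$, Minkowski's inequality gives
\[
\Big(\fint_\gamma J^{2p}\,ds\Big)^{\frac1{2p}}\leq C\eps\int_0^\ell\Big(\frac t\ell\Big)^{\frac{p+1-n}{2p}}\frac{dt}t\leq C\eps.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:closed}
Each $\omega^i$ satisfies \eqref{eq:circ} for all closed curves in $B(x_0,1)$, with $\kappa=C\eps^2$.
\end{claim}

\begin{proof}
Fix $\eta>0$. Consider closed polygons with vertices $q_0,\dots,q_N=q_0$, whose edges are minimizing geodesics of length at most $\eta$, and such that $q_0\in B(x_0,1)$ and $N\eta\leq4$. They lie in $U$. We show by induction on $N$ that the integral of $\omega^i$ over such a polygon is at most $C\eps^2N\eta$ in absolute value. The case $N=1$ is trivial.

For $N\geq2$, choose indices $j<l$, with $m=l-j\geq2$ as small as possible, such that
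\[
\dist(q_j,q_l)\leq\eta\lfloor m/2\rfloor .
\]
The pair $(0,N)$ satisfies this inequality, so the choice is possible. Let $\gamma'$ be the loop formed by the edges from $q_j$ to $q_l$ and a minimizing geodesic back to $q_j$. Its length is at most $\frac32m\eta\leq6$.

This loop is thin. Indeed, suppose that the edges starting at $q_k$ and $q_{k'}$, with $j\leq k<k'<l$, both meet a ball of radius $s$. Then $\dist(q_k,q_{k'})\leq2s+2\eta$, and the minimality of $m$ gives $k'-k\leq4s/\eta+5$. Each edge spends length at most $\min(\eta,2s)$ in the ball. The total is at most $(4s/\eta+6)\min(\eta,2s)\leq16s$, and the closing geodesic adds at most $2s$.

Now replace the $m$ edges from $q_j$ to $q_l$ by that geodesic, cut into $\lfloor m/2\rfloor$ equal edges. This lowers $N$ by at least $m/2$. By Claim \ref{cl:thin}, it changes the integral by at most $C\eps^2m\eta$. This closes the induction.

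Subdividing and letting $\eta\to0$, we obtain \eqref{eq:circ} for closed curves of length at most $3$ that meet $B(x_0,1)$. A longer closed curve in $B(x_0,1)$ can be cut into arcs of length between $\frac12$ and $1$. Joining their endpoints to $x_0$ by minimizing geodesics writes it as a sum of loops of length at most $3$, with total length at most $6|\gamma|$.
\end{proof}

For $x\in B(x_0,1)$, define
\[
y^i(x)=\inf\Big\{\int_\gamma\omega^i+\kappa|\gamma|\ :\ \gamma\subset B(x_0,1)\text{ goes from }x_0\text{ to }x\Big\}.
\]
This is finite by Claim \ref{cl:closed}. If $\sigma$ is a short geodesic from $x$ to $x'$, concatenation gives $|y^i(x')-y^i(x)-\int_\sigma\omega^i|\leq\kappa|\sigma|$. So $y^i$ is locally Lipschitz and $|dy^i-\omega^i|\leq\kappa$ a.e. Since $\omega^i$ is continuous, we can mollify with a partition of unity and assume that $y^i$ is smooth, with
\[
|dy^i-\omega^i|\leq2\kappa,\qquad y^i(x_0)=0 .
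\]
Then $y=(y^1,\dots,y^n)$ is a local diffeomorphism which changes lengths by a factor $1+O(\eps^2)$. Lifting the segments issued from the origin, we obtain a smooth right inverse $z\colon\B_{1/2}\to B(x_0,1)$ with $z(0)=x_0$. The first estimate in \eqref{eq:bilip} follows, and with it the upper bound in the second one.

For the lower bound, let $\xi,\xi'\in\B_{1/4}$ and join $z(\xi)$ to $z(\xi')$ by a minimizing geodesic $\gamma$. It lies in $B(x_0,1)$ and $|\gamma|\leq2|\xi-\xi'|$. By Claim \ref{cl:thin},
\[
|\xi-\xi'|=\Big|\int_\gamma dy\Big|\leq|\vPsi(\xi)-\vPsi(\xi')|+C\eps^2|\xi-\xi'| .
\]
Finally, let $\xi\in\B_{1/8}$. For $t\leq1/200$, the ball $B(z(\xi),8t)$ lies in $z(\xi+\B_{16t})$, so $a(z(\xi),t)^2\leq Ct^{-n}\int_{\xi+\B_{16t}}|\vII|^2\circ z$. For larger $t$ we have $a\leq C\eps$. Integrating in $t$ and using \eqref{eq:frame} gives \eqref{eq:conn}.
\end{proof}

\subsection{The continuity argument}

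\begin{proof}[Proof of Proposition \ref{pr:local}]
Let $\rho(x)$ be the supremum of the radii $s$ for which there is a smooth embedding $z\colon\B_s\to\Sigma$ with $z(0)=x$ and $\frac14\delta_{ij}\leq(z^*g)_{ij}\leq4\delta_{ij}$. The function $\rho$ has a positive lower bound on each compact set.

If $\rho\geq R'/K$ on $B(x,10R')$, then $B(x,R')$ is $\Lambda(n,K)$-regular. Indeed, for $t\leq R'/(10K)$ the required inequalities are read in a chart. For larger $t$, the balls involved are covered by at most $C(n,K)$ balls of radius $R'/(1000K)$, and the Poincaré inequality follows by chaining these.

Let $D(x)=R-\dist(x_0,x)$ and $\lambda=\sup_{B(x_0,R)}D/\rho<+\infty$. Suppose that $\lambda>10^5$, and choose $x$ with $D(x)>\frac\lambda2\rho(x)$. On $B(x,D(x)/2)$ we have $\rho\geq D(x)/(2\lambda)\geq\rho(x)/4$. Hence $B(x,800\rho(x))$ is $\Lambda(n)$-regular. If $\eps_0$ is small, Lemma \ref{lm:apriori} gives a chart of radius $2\rho(x)$ at $x$, which is a contradiction. Thus $\lambda\leq10^5$, the ball $B(x_0,R/20)$ is $\Lambda(n)$-regular, and Lemma \ref{lm:apriori} applies to it.
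\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Morrey}]
Apply Proposition \ref{pr:local} with $R\to\infty$ and with $\eps+1/R$ in place of $\eps$. The image of the embedding $z_R$ contains $B(x_0,c_0R)$, and $|z_R^{-1}|\leq2\dist(x_0,\cdot)$ there. By the Arzelà--Ascoli theorem, a subsequence converges to a bi-Lipschitz homeomorphism $z\colon\R^n\to\Sigma$. The second estimate in \eqref{eq:bilip} passes to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
For the graph of a smooth function $u$, we have $|\vII|\leq|\nabla^2u|/w$ and $d\mu=w\,dx$, where $w=\sqrt{1+|\nabla u|^2}$. So $E\leq\|\nabla^2u\|_{L^n}^n$. For the global statement, apply Theorem \ref{th:Morrey} with $p=n$ to mollifications of $u$. They converge locally uniformly, so a subsequence of the parametrizations converges to a parametrization of the graph of $u$. For the local statement, let $\chi$ be a cut-off function on a small ball $B$, and let $l$ be the affine function with the same mean and mean gradient as $u$ on $B$. The function $l+\chi(u-l)$ has Hessian bounded in $L^n$ by $C\|\nabla^2u\|_{L^n(B)}$, so the global statement applies to it.
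\end{proof}

\section{Weak immersions with small energy}\label{sec:small}

From now on, $n\geq3$ and $\eps_0$ refers to $p=n$. In this section, we prove Theorem \ref{th:main} for a weak immersion of any $\Sigma$ such that $\eps:=\|\vII\|_{L^n}$ is small. We first transfer the chart of Section \ref{sec:Morrey} to weak immersions. We then multiply the coframe by a continuous matrix to make it closed, or closed and co-closed.

\begin{lemma}\label{lm:weak}
If $\eps\leq\eps_0/2$, there are coordinates $z$ and a tangent frame of $\vPsi=\vPhi\circ z$ such that \eqref{eq:bilip} holds on $\R^n$ and $|\Omega|\leq CI_1(|\vII|^2\circ z)$. In particular,
\begin{equation}\label{eq:Omega}
\|\omega^i-dx^i\|_{L^\infty}+\|\Omega\|_{L^n}\leq C\eps^2,\qquad\|\Omega\|_{L^{(n,1)}}\leq C\|\vII\|^2_{L^{(n,2)}} .
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{pr:local} with $R=k$ to the immersions $\vPhi_k$ of Lemma \ref{lm:approx}. The metrics $g_k$ are uniformly comparable to $h$. As in the proof of Theorem \ref{th:Morrey}, a subsequence of the $z_k$ converges locally uniformly to coordinates $z$, and $\nabla\vPsi_k\rightharpoonup\nabla\vPsi$ weakly-$*$. By \eqref{eq:structure}, \eqref{eq:conn} and \eqref{eq:Riesz}, the frames $e^k_i$ are bounded in $W^{1,n}_{\loc}$. So a subsequence converges a.e.\ and weakly to an orthonormal family $e_i$. Both \eqref{eq:bilip} and the identity $\dr_j\vPsi_k=\sum_i(e_i^k\cdot\dr_j\vPsi_k)e_i^k$ pass to the limit, so $(e_i)$ is a tangent frame.

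The densities of $(z_k^{-1})_\#(|\vII_k|^2\mu_k)$, extended by zero, are bounded in $L^{n/2}$ and converge weakly to the density of $(z^{-1})_\#(|\vII|^2\mu)$. Hence their Riesz potentials converge weakly in $L^n$. Since $\Omega_k\rightharpoonup\Omega$ in $L^n_{\loc}$, the inequality \eqref{eq:conn} passes to the limit by convexity. Then \eqref{eq:Omega} follows from \eqref{eq:Riesz}.
\end{proof}

\subsection{Correction of the coframe}

We write $\omega$ for the column $(\omega^1,\dots,\omega^n)$. For a row vector $b$, we set $b\omega=\sum b_j\omega^j$.

\begin{lemma}\label{lm:closed}
Let $\omega$ be a coframe on $\R^n$ with $\|\omega-dx\|_{L^\infty}+\|d\omega\|_{L^n}\leq\delta\leq\delta(n)$. There is a continuous matrix field $A$ such that $d(A\omega)=0$ and $\|A-I\|_{L^\infty}+\|\nabla A\|_{L^n}\leq C\delta$.
\end{lemma}

\begin{proof}
Consider the Banach space of continuous row vectors with finite norm $\|b\|=\|b\|_{L^\infty}+\|\nabla b\|_{L^n}$. The operator $Tb=d(b\omega)=\sum(db_j\wedge\omega^j+b_j\,d\omega^j)$ takes values in the closed $2$-forms of $L^n$, and $\|Tb-d(b\,dx)\|_{L^n}\leq C\delta\|b\|$. Let $F\in L^n$ be closed. Mollifying the form given by Theorem \ref{th:BB}, we find a continuous $b$ with $\|b\|\leq C\|F\|_{L^n}$ and $\|d(b\,dx)-F\|_{L^n}\leq\frac14\|F\|_{L^n}$. For small $\delta$, we get $\|Tb-F\|_{L^n}\leq\frac12\|F\|_{L^n}$. Iterating, we solve $Tb=F$ with $\|b\|\leq2C\|F\|_{L^n}$. Take $Tb^i=d\omega^i$ and $A=I-(b^i_j)$.
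\end{proof}

\begin{lemma}\label{lm:harmonic}
Let $\omega$ be a coframe on $\R^n$, $g=\sum\omega^i\otimes\omega^i$ and $V=|d\omega|+|d^{*_g}\omega|$. Assume that $\|\omega-dx\|_{L^\infty}+\|V\|_{L^n}\leq\delta$ with $0<\delta\leq\delta(n)$, and that $V\in L^{(n,1)}$. There is a continuous invertible matrix field $A$ such that $d(A\omega)=0$, $d^{*_g}(A\omega)=0$ and, in operator norm,
\begin{equation}\label{eq:A}
|A|,\ |A^{-1}|\leq\exp\big(C\|V\|_{L^{(n,1)}}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the space of row vectors $b$ vanishing at infinity, with norm $\|\nabla b\|_{L^{(n,1)}}$. Let $\mathcal Y$ be the space of pairs formed by a closed $2$-form and a function, both in $L^{(n,1)}$. Set
\[
L_0b=\big(d(b\,dx),d^*(b\,dx)\big),\qquad L_1b=\big(d(b\omega),d^{*_g}(b\omega)\big),\qquad L_t=(1-t)L_0+tL_1 .
\]
These operators send $\mathcal X$ and the constants into $\mathcal Y$. Pointwise, $L_tb=\ell_t(\nabla b)+\sum b_jF_t^j$, where $\ell_t$ is linear, $|\ell_t-\ell_0|\leq C\delta$ and $|F_t^j|\leq CV$. By the Hodge decomposition, $L_0\colon\mathcal X\to\mathcal Y$ is an isomorphism. So for small $\delta$,
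\begin{equation}\label{eq:Fredholm}
\|b\|_{\mathcal X}\leq C\|L_tb\|_{\mathcal Y}+C\|Vb\|_{L^{(n,1)}} .
\end{equation}
The map $b\mapsto Vb$ is compact: a bounded sequence of $\mathcal X$ is bounded in $L^\infty$ and has an a.e.\ convergent subsequence, and dominated convergence holds in $L^{(n,1)}$. Hence each $L_t$ is semi-Fredholm, and therefore Fredholm of index zero.

Let $\mathcal S$ be the set of $(t,A)\in[0,1]\times(I+\mathcal X^n)$ such that $L_t$ annihilates every row of $A$. Let $\mathcal G\subset\mathcal S$ be the subset where $A$ is everywhere invertible and $W:=A^{-1}dA$ satisfies $\|W\|_{L^n}\leq\sqrt\delta$.

\emph{Step 1: Estimates on $\mathcal G$.} Multiplying the equations by $A^{-1}$, we find that the rows of $W$ satisfy $\ell_t(W^k)=-F_t^k$. So $|\ell_0(W^k)|\leq C\delta|W|+CV$. Write $W=dU+W'$ with $d^*W'=0$. Since $dW=-W\wedge W$, we have $|W'|\leq CI_1(|W|^2)$. The rows of $U$ satisfy $L_0U^k=\ell_0(W^k-W'^k)$. For $q\in\{1,n\}$, the boundedness of the Riesz transforms and \eqref{eq:Riesz} give
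\[
\|W\|_{L^{(n,q)}}\leq C\big(\delta+\sqrt\delta\big)\|W\|_{L^{(n,q)}}+C\|V\|_{L^{(n,q)}} .
\]
Thus $\|W\|_{L^n}\leq C\delta<\sqrt\delta$ and $\|W\|_{L^{(n,1)}}\leq C\|V\|_{L^{(n,1)}}$. The functions $\log|A|$ and $\log|A^{-1}|$ vanish at infinity, and their gradients are bounded by $C|W|$. This proves \eqref{eq:A}. It follows that $\mathcal G$ is bounded, and is open and closed in $\mathcal S$. By \eqref{eq:Fredholm}, it is compact.

\emph{Step 2: Continuation.} Let $(t,A)\in\mathcal G$, and let $b\in\mathcal X$ with $L_tb=0$. Adding multiples of $b$ to the first row of $A$ gives a connected subset of $\mathcal S$, which must lie in $\mathcal G$. Since $\mathcal G$ is bounded, $b=0$. So $L_t$ is invertible, and the solution $A$ extends continuously to nearby values of $t$. The projection of $\mathcal G$ to $[0,1]$ is therefore open. It is compact and contains $0$, since $(0,I)\in\mathcal G$. Hence it contains $1$.
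\end{proof}

\subsection{Construction of the coordinates}

\begin{proof}[Proof of Theorem \ref{th:main} when $\eps=\|\vII\|_{L^n}$ is small]
We work in the coordinates $z$ of Lemma \ref{lm:weak}. We first show that
\begin{equation}\label{eq:CZ}
\|\vII\|_{L^{(n,q)}}\leq C\|\vH\|_{L^{(n,q)}}\qquad\text{for }q\in\{2,n\}.
\end{equation}
Equation \eqref{eq:Gauss} reads
\begin{equation}\label{eq:Gauss2}
\di(G\nabla P)=\di f+M\nabla P,\qquad|G-I|\leq C\eps^2,\quad|f|\leq C|\vH|,\quad|M|\leq C|\vII| .
\end{equation}
A harmonic field in $L^n(\R^n)$ vanishes. So $\nabla P=\nabla\Delta^{-1}\di f+\mathcal T(\nabla P)$, where
\[
\mathcal TX=\nabla\Delta^{-1}\big(\di((I-G)X)+MX\big).
\]
By \eqref{eq:Riesz}, $\mathcal T$ has norm at most $C\eps$ on both $L^n$ and $L^{(n,2)}$. Summing the Neumann series proves \eqref{eq:CZ}.

For item 1, take $A$ from Lemma \ref{lm:closed}, which applies with $\delta=C\eps^2$ by \eqref{eq:structure} and \eqref{eq:Omega}. Write $A\omega=dy$. Since $|\nabla y-I|\leq C\eps^2$, the map $y$ is a $(1+C\eps^2)$-bi-Lipschitz homeomorphism of $\R^n$. In the coordinates $z\circ y^{-1}$, we have
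\begin{equation}\label{eq:new}
(g^{ij})=AA^T,\qquad\dr_j\vPsi=\sum_i(A^{-1})^i_j\,e_i .
\end{equation}
Item 1 follows from \eqref{eq:structure}, \eqref{eq:bilip} and \eqref{eq:CZ}.

For item 2, take $A$ from Lemma \ref{lm:harmonic} instead. By \eqref{eq:Omega} and \eqref{eq:CZ}, $\|V\|_{L^{(n,1)}}\leq C\|\vH\|^2_{L^{(n,2)}}$. The components of the map $y$ with $dy=A\omega$ are Lipschitz and harmonic. Near any point $x$, the map $A(x)^{-1}y$ is a small Lipschitz perturbation of the identity. By \eqref{eq:A}, $y$ is thus locally bi-Lipschitz with a uniform constant. So it is a covering of $\R^n$, and hence a bi-Lipschitz homeomorphism. The estimate follows from \eqref{eq:new} and \eqref{eq:A}.
\end{proof}

We shall also need a local version of item 1.

\begin{corollary}\label{cor:chart}
There exist $\eps_1,c_1>0$ such that the following holds. If $\vPhi$ is smooth and complete and $\|\vII\|_{L^n(B(x,1))}\leq\eps$ with $0<\eps\leq\eps_1$, there is a smooth embedding $z\colon\B_{c_1}\to B(x,1)$ with $z(0)=x$ such that $\vPsi=\vPhi\circ z$ is $(1+C\eps^2)$-bi-Lipschitz and $\|\nabla^2\vPsi\|_{L^n}\leq C\eps$.
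\end{corollary}

\begin{proof}
Take the chart of Proposition \ref{pr:local} and a cut-off function $\chi\in C_c^\infty(\B_r)$ equal to $1$ on $\B_{r/2}$. Apply Lemma \ref{lm:closed} to $dx+\chi(\omega-dx)$. The resulting map $y$ is of class $C^1\cap W^{2,n}_{\loc}$, and \eqref{eq:new} holds on $y(\B_{r/2})$. Replace $y$ by a smooth approximation in $C^1\cap W^{2,n}$.
\end{proof}

\section{Immersions with large energy}\label{sec:large}

In this section, we prove items 1 and 2 of Theorem \ref{th:threshold}. Until the last step, all immersions are smooth and complete. We call $\Sigma$ \emph{standard} if there is a locally bi-Lipschitz homeomorphism from $\Sigma$ onto $\R^n$.

\subsection{Regularization}

\begin{lemma}\label{lm:reg}
There exist $\eps_2\in(0,\eps_0/2)$ and $c_2>0$ such that the following holds. Let $Z\subset\Sigma$ and $Z'=\bigcup_{x\in Z}B(x,1)$. Assume that $\|\vII\|_{L^n(B(x,1))}\leq\eps\leq\eps_2$ for all $x\in Z$. Then there is a smooth immersion $\vY$, equal to $\vPhi$ outside $Z'$, such that
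\[
|\vY-\vPhi|+|g_{\vY}-g|\leq C\eps,\qquad E(\vY;Z')\leq CE(\vPhi;Z'),
\]
and $|P_{\vY}(x')-P_{\vY}(x'')|\leq C\eps\dist(x',x'')^{\frac1{n+1}}$ whenever $x',x''\in B(x,c_2)$ with $x\in Z$.
\end{lemma}

\begin{proof}
\emph{Step 1: One modification.} Let $\lambda=c_1/100$ and $x\in Z$. Let $\vPhi'$ be a smooth immersion with $\frac12g\leq g_{\vPhi'}\leq2g$ and $\eps':=\|\vII_{\vPhi'}\|_{L^n(B(x,\lambda))}\leq\eps_1$. After a fixed dilation, Corollary \ref{cor:chart} gives a chart $\vPsi\colon\B_3\to\R^d$ of $\vPhi'$ inside $B(x,\lambda)$. By the Poincaré inequality, $\vPsi=l+w$ with $l$ affine and $\|w\|_{W^{2,n}}\leq C\eps'$. In particular, $|w|\leq C\eps'$ and $|g_l-\delta_{ij}|\leq C\eps'$.

Choose $s\in(1,2)$ such that $w$, $\nabla w$ and $\nabla^2w$ are bounded by $C\eps'$ in $L^n(\dr\B_s)$. The sphere has dimension $n-1$ and $\frac1n>\frac1{n+1}$, so $W^{1,n}(\dr\B_s)\hookrightarrow W^{1-\frac1{n+1},n+1}(\dr\B_s)$. By the trace theorem, there is $\tilde w$ with the same boundary values and normal derivative as $w$, such that $\|\tilde w\|_{W^{2,n+1}(\B_s)}\leq C\eps'$. By density, we may assume that $w-\tilde w\in C_c^\infty(\B_s)$. We replace $\vPsi$ by $l+\tilde w$ on $\B_s$.

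Since $\|\tilde w\|_{C^1}\leq C\eps'$, the immersion and its metric change by at most $C\eps'$. On the disc corresponding to $\B_s$, the new second fundamental form is bounded by $C\eps'$ in $L^{n+1}$. This disc contains $B(x,2\lambda')$ for a fixed $\lambda'>0$.

\emph{Step 2: Iteration.} Let $\{x_a\}$ be a maximal $\lambda'$-separated subset of $Z$. By Corollary \ref{cor:chart}, each ball $B(x_a,10\lambda)$ contains at most $m=m(n,d)$ of these points. So they split into $m$ families, each of which is $10\lambda$-separated. We perform Step 1 at all the points of the first family, then of the second, and so on. At each of the $m$ stages, the energy on $Z'$ and the supremum over $a$ of the energy on $B(x_a,\lambda)$ are multiplied by at most $C$. So the process can be completed if $\eps_2$ is small, and the final immersion $\vY$ satisfies the first two estimates.

For $x\in Z$, the ball $B(x,\lambda')$ is covered by the discs and meets a bounded number of them. Near each of its points, $\vY$ agrees with the immersion produced on the last disc containing that point. Hence $\|dP_{\vY}\|_{L^{n+1}(B(x,\lambda'))}\leq C\eps$. Morrey's embedding in a chart of $\vPhi$ gives the Hölder estimate with $c_2=\lambda'/4$.
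\end{proof}

\begin{lemma}\label{lm:finite}
For every $T>0$, there is $L=L(n,d,T)$ with the following property. If $\Sigma$ is standard and $\|\vII\|_{L^n(B(x,1))}\leq\eps_2$ for all $x$, then every ball of radius $T$ has an $L$-bi-Lipschitz embedding into $\R^n$.
\end{lemma}

\begin{proof}
Suppose that the best constants of some balls $B(x_k,T)\subset\Sigma_k$ tend to infinity. Apply Lemma \ref{lm:reg} with $Z=\Sigma_k$. If $\eps_2$ is small, then near each point $\vY_k$ is a graph over a tangent ball of fixed radius, with uniformly bounded $C^{1,\frac1{n+1}}$ norm. The metrics $g_{\vY_k}$ thus have charts of uniform size, with uniformly elliptic and uniformly Hölder coefficients and transition maps bounded in $C^{1,\frac1{n+1}}$. By the Cheeger--Gromov compactness theorem \cite[Theorem 11.3.6]{Pe}, a subsequence of $(\Sigma_k,g_{\vY_k},x_k)$ converges in the pointed $C^0$ sense. So there is $k_0$ such that, for $k\geq k_0$, the balls $B(x_k,T)$ embed with a uniform bi-Lipschitz constant into a fixed compact subset of $\Sigma_{k_0}$. This subset has a bi-Lipschitz embedding into $\R^n$, because $\Sigma_{k_0}$ is standard. This is a contradiction.
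\end{proof}

\subsection{Annuli of small energy}

\begin{lemma}\label{lm:annulus}
For every $\delta>0$, there exist $K\geq10$ and $\eta\in(0,\delta)$ with the following property. Assume that $\Sigma$ is non-compact, $\vPhi(x_0)=0$, and $\|\vII\|_{L^n(\mathcal A)}\leq\eta$, where $\mathcal A=B(x_0,6)\setminus B(x_0,1/K)$. Then there are:
\begin{enumerate}
\item a smooth immersion $\vY$, equal to $\vPhi$ outside $\mathcal A$, with $\frac12g\leq g_{\vY}\leq2g$ and $E(\vY;\mathcal A)\leq\delta$;
\item a compact connected smooth domain $N$ with $B(x_0,1/K)\subset N\subset B(x_0,4)$, whose boundary components have disjoint collars in $N$ of the following form. On each collar, $\vY$ parametrizes the graph of a map $u$ over the annulus $\{1\leq|\xi|\leq2\}$ of some $n$-plane, with $\|u\|_{C^1}+\|\nabla^2u\|_{L^n}\leq\delta$, and $\dr N$ corresponds to $|\xi|=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
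Let $r=\dist(x_0,\cdot)$. Apply Lemma \ref{lm:reg} at scale $1/K$ with $Z=\{2/K\leq r\leq5\}$. This gives item 1, with $E(\vY;\mathcal A)\leq C\eta^n$. We write $o(1)$ for a quantity bounded by $C/K+C(K)\eta$; we shall choose $K$ large and then $\eta$ small. Along any path in $Z$ of length at most $100$, the projection $P_{\vY}$ varies by $o(1)$.

Let $r(x)\leq5$ and let $\gamma$ be a minimizing geodesic from $x_0$ to $x$. Writing $\vY(x)=\int_\gamma d\vY$, we get
\begin{equation}\label{eq:tangent}
\big|(I-P_{\vY}(x))\vY(x)\big|=o(1).
\end{equation}
Cut $\gamma\cap Z$ into at most $CK$ arcs of equal length $s\leq c_1/(2K)$. The chords $v,v'$ of the images under $\vPhi$ of two consecutive arcs satisfy $|v|,|v'|\leq s$. By Corollary \ref{cor:chart}, $|v+v'|\geq2s(1-C\eta^2)$. Hence $|v-v'|\leq C\eta s$. Summing the chords, we obtain $|\vPhi(x)|=r(x)+o(1)$, and so $|\vY(x)|=r(x)+o(1)$.

Therefore the set $\{x\in B(x_0,4):\frac12\leq|\vY|\leq3\}$ is a compact subset of $Z$. By \eqref{eq:tangent}, the gradient of $|\vY|$ has norm $1+o(1)$ on it. Let $\mathcal W$ be one of its components. The gradient flow identifies $\mathcal W$ with $S\times[\frac12,3]$, where $S=\mathcal W\cap\{|\vY|=1\}$ is closed and connected. Fix $x_1\in S$, put $\Pi=P_{\vY}(x_1)$, and consider the map $F=|\vY|\,\Pi\vY/|\Pi\vY|$.

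On the intrinsic ball of $S$ of centre $x_1$ and radius $10$, we have $P_{\vY}=\Pi+o(1)$ and $\Pi\vY=\vY+o(1)$. So $F$ maps this ball into the unit sphere $\s^{n-1}$ of the range of $\Pi$, and is an almost isometric local diffeomorphism. Lift the half great circles issued from $F(x_1)$. Their endpoints lie in a discrete fibre and depend continuously on the initial direction, which ranges over $\s^{n-2}$. Since $n\geq3$, this sphere is connected and the endpoints coincide. We obtain a continuous section $\s^{n-1}\to S$, whose image is open and closed. Thus $F\colon S\to\s^{n-1}$ is a diffeomorphism and $S$ lies in the ball considered.

It follows that $P_{\vY}=\Pi+o(1)$ and $\Pi\vY=\vY+o(1)$ on all of $\mathcal W$. Then $F$ is a one-sheeted covering of $\{\frac12\leq|\xi|\leq3\}$ by $\mathcal W$, and $\vY\circ F^{-1}$ is $o(1)$-close to the inclusion in $C^1$. So $\mathcal W\cap\{1\leq|\Pi\vY|\leq2\}$ is the graph of a map $u$ with $\|u\|_{C^1}=o(1)$ and $|\nabla^2u|\leq C|\vII_{\vY}|$. Remove the sets $\mathcal W\cap\{|\Pi\vY|>2\}$ from $\{x\in B(x_0,4):|\vY|\leq3\}$, and let $N$ be the component of $x_0$ in what remains.
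\end{proof}

Let $\chi$ be a cut-off function which vanishes near $\{|\xi|\leq1\}$ and equals $1$ near $\{|\xi|\geq2\}$. To each collar we associate a \emph{cap}, the graph of $\chi u$ over $\{|\xi|\leq2\}$, and a \emph{flat end}, the graph of $(1-\chi)u$ over $\{|\xi|\geq1\}$. For $\delta\leq1$, both have energy at most $C\delta$.

\begin{lemma}\label{lm:CL}
Let $\vPhi\colon M^n\to\R^d$ be a connected smooth immersion. If $M$ is closed, then $E(\vPhi)\geq\Theta_n$. If, outside a compact set, it consists of $m\geq1$ exteriors of balls in affine $n$-planes, then $E(\vPhi)\geq(m-1)\Theta_n$.
\end{lemma}

\begin{proof}
Let $v$ be a standard Gaussian vector of $\R^d$, and let $\nu(v)$ be the number of critical points of $f_v=v\cdot\vPhi$. The map $(x,v)\mapsto v$ from the normal bundle to $\R^d$ has Jacobian $|\det(\vII\cdot v)|$. By the area formula,
\[
\mathbb E\,\nu=(2\pi)^{-n/2}\int_M\mathbb E\,|\det(\vII\cdot v)|\,d\mu .
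\]
We have $|\det(\vII\cdot v)|\leq n^{-n/2}|\vII\cdot v|^n$. In a suitable orthonormal basis, $|\vII\cdot v|^2=\sum\lambda_av_a^2$ with $\lambda_a\geq0$ and $\sum\lambda_a=|\vII|^2$. By convexity, $\mathbb E|\vII\cdot v|^n\leq|\vII|^n\,\mathbb E|v_1|^n$. So $\mathbb E\,\nu\leq c(n)E(\vPhi)$. For the round sphere all these inequalities are equalities and $\nu=2$ almost surely. Hence $c(n)=2/\Theta_n$.

If $M$ is closed, then $\nu\geq2$. In the second case, for almost every $v$, the function $f_v$ is Morse and its gradient is bounded below outside a compact set. For $T$ large, $\{f_v\leq-T\}$ is a disjoint union of $m$ half-spaces. Up to homotopy, $M$ is obtained from this set by attaching one cell for each critical point. Since $M$ is connected, there are at least $m-1$ critical points of index $1$. The same argument for $-f_v$ gives $m-1$ critical points of index $n-1\neq1$. So $\nu\geq2(m-1)$.
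\end{proof}

\subsection{Removing the concentration of curvature}

\begin{lemma}\label{lm:surgery}
Let $\delta>0$ be small, and let $K,\eta$ be as in Lemma \ref{lm:annulus}. Assume that $\Sigma$ is standard and that $\|\vII\|_{L^n(B(x_0,6R)\setminus B(x_0,R/K))}\leq\eta$. Put $E_{\rm out}=E(\vPhi;\Sigma\setminus B(x_0,R/K))$. Then one of the following holds.
\begin{enumerate}
\item $E(\vPhi)\geq2\Theta_n-C\delta$ and $E_{\rm out}\geq\Theta_n-C\delta$.
\item There is a complete smooth immersion $\vPhi'\colon\Sigma'\to\R^d$ which coincides with $\vPhi$ outside compact sets, with $E(\vPhi')\leq E_{\rm out}+C\delta$. If moreover $\|\vII\|_{L^n(B(x,\rho))}\leq\eps_2$ for all $x$, then $(\Sigma,g)$ and $(\Sigma',g_{\vPhi'})$ are bi-Lipschitz equivalent, with a constant depending only on $n$, $d$ and an upper bound for $R/\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $R=1$ and $\vPhi(x_0)=0$. Take $\vY$ and $N$ from Lemma \ref{lm:annulus}, and let $m\geq1$ be the number of components of $\dr N$.

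Suppose that $m\geq2$. Replacing the collars by flat ends, we get $E(\vY;N)\geq(m-1)\Theta_n-Cm\delta$ from Lemma \ref{lm:CL}. Since $\Sigma$ is homeomorphic to $\R^n$, each boundary sphere separates it, and only one of the $m$ components of $\Sigma\setminus\operatorname{int}N$ is non-compact. Closing a compact one with a cap, we get $E(\vY;\Sigma\setminus N)\geq\Theta_n-C\delta$. As $m\geq2$ and $\delta$ is small, item 1 follows.

Suppose that $m=1$. Let $\vPhi'$ be obtained from $\vY$ by replacing $N$ with the cap. The energy bound is immediate. Under the additional assumption, Lemma \ref{lm:finite} gives an embedding $f\colon N\to\R^n$ with controlled bi-Lipschitz constant. By invariance of domain, $f(\operatorname{int}N)$ is the bounded component of $\R^n\setminus f(\dr N)$. Apply Theorem \ref{th:Sch} to $f$ composed with the graph parametrization of the collar, and compose the result with $f^{-1}$. We obtain a homeomorphism from the cap to $N$, with controlled bi-Lipschitz constant, which is the identity on the common boundary. Extend it by the identity of $\Sigma\setminus N$.
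\end{proof}

\begin{proof}[Proof of items 1 and 2 of Theorem \ref{th:threshold}]
\emph{Step 1: Smooth immersions with $E\leq\gamma<2\Theta_n$.} Let $\Sigma$ be standard. Fix $\delta$ such that the constant in Lemma \ref{lm:surgery} satisfies $2\Theta_n-C\delta>\gamma$ and $C\delta\leq\eps_2^n/2$. If $E(\vPhi)\leq\eps_2^n$, Theorem \ref{th:Morrey} applies. Otherwise, after a dilation, there is $x_0$ such that
\begin{equation}\label{eq:scale}
\|\vII\|_{L^n(B(x,1))}\leq\eps_2\quad\text{for all }x,\qquad\|\vII\|_{L^n(B(x_0,2))}>\eps_2 .
\end{equation}
For $R_j=2K(6K)^j$, the annuli $B(x_0,6R_j)\setminus B(x_0,R_j/K)$ are disjoint. So one of them, with $0\leq j\leq\gamma/\eta^n$, has energy at most $\eta^n$. Item 1 of Lemma \ref{lm:surgery} is excluded. Item 2 gives an immersion $\vPhi'$ with $E(\vPhi')\leq E(\vPhi)-\eps_2^n/2$, which is bi-Lipschitz equivalent to $\vPhi$ with a constant depending only on $n,d,\gamma$. In particular $\Sigma'$ is standard. After at most $2\gamma/\eps_2^n$ repetitions, the energy is at most $\eps_2^n$. Hence $\mathcal D(\vPhi)\leq C(n,d,\gamma)$.

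\emph{Step 2: Weak immersions.} Let $\vPhi_k$ be given by Lemma \ref{lm:approx}. Under the assumption of item 2, Step 1 bounds $\mathcal D(\vPhi_k)$ for large $k$. Assume now only that $E(\vPhi)<+\infty$, and fix a small $\delta$. The curvature measures converge in total variation and the $g_k$ are uniformly comparable to $h$. So there are $\rho$ and $R$, independent of $k$, such that $\|\vII_k\|_{L^n}\leq\eps_2$ on every $g_k$-ball of radius $\rho$, and $E_{\rm out}\leq\eta^n$. Item 1 of Lemma \ref{lm:surgery} is again excluded. Item 2 and Theorem \ref{th:Morrey} show that $\mathcal D(\vPhi_k)$ is bounded.

In both cases, there are coordinates $z_k$ with $z_k(0)=x_0$ and $L^{-2}\delta_{ij}\leq(z_k^*g_k)_{ij}\leq L^2\delta_{ij}$. A subsequence converges locally uniformly to coordinates $z$. The map $\vPhi\circ z$ is $L$-Lipschitz, which is the upper bound for $z^*g$. The inequality $|d(z_k^{-1})(v)|^2\leq L^2g_k(v,v)$ passes to the limit by weak lower semicontinuity, which is the lower bound. So $\mathcal D(\vPhi)\leq2\log L$. For small energies, the factor $E^{2/n}$ comes from Lemma \ref{lm:weak}.
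\end{proof}

\section{Immersions with small mean curvature}\label{sec:mean}

By Section \ref{sec:small} and Lemma \ref{lm:approx}, Theorem \ref{th:main} follows from the next lemma.

\begin{lemma}
For every $\eps_3>0$, there is $\eps_*>0$ such that every complete smooth immersion of $\R^n$ into $\R^d$ with $E<+\infty$ and $\|\vH\|_{L^n}\leq2\eps_*$ satisfies $\|\vII\|_{L^n}\leq\eps_3$.
\end{lemma}

\begin{proof}
We may assume that $\eps_3$ is small. Suppose that there are such immersions $\vPhi_k$ with $\|\vH_k\|_{L^n}\to0$ and $\|\vII_k\|_{L^n}>\eps_3$. For $a\in\R^d$, set
\[
\theta_k(a,r)=\frac{\mu_k(\{|\vPhi_k-a|\leq r\})}{|\B_1|\,r^n}.
\]
We use two results of Allard \cite{Al}. First, integral varifolds with locally bounded mass, whose first variations tend locally to zero, subconverge to a stationary integral varifold. Second, there is $\sigma=\sigma(n,d)>0$ such that a stationary integral varifold in $\R^d$ with density at infinity at most $1+\sigma$ is zero or a plane of multiplicity one.

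\emph{Step 1: Area ratios at infinity.} Fix $k$ and $\tau>0$. Apply Lemma \ref{lm:surgery} with $\delta$ small and $R$ large, and then Theorem \ref{th:Morrey}. Outside a compact set, $\vPhi_k$ coincides with a $(1+\tau)$-bi-Lipschitz embedding of $\R^n$. In particular, it is proper. Under such an embedding, the preimage of a ball of radius $r$ has diameter at most $2(1+\tau)r$. By the isodiametric inequality, $\theta_k(a,r)\leq(1+\tau)^{2n}+O(r^{-n})$ uniformly in $a$. Hence $\limsup_{r\to\infty}\sup_a\theta_k(a,r)\leq1$.

\emph{Step 2: For large $k$, we have $\theta_k\leq1+\sigma$ at all points and scales.} Otherwise, by Step 1, we can translate and dilate a subsequence so that $\theta_k(0,1)>1+\sigma$ and $\theta_k(0,r)\leq1+\sigma$ for $r\geq2$. By Hölder's inequality, the first variations tend locally to zero. The limit varifold is zero or a plane of multiplicity one. Yet it gives mass at least $(1+\sigma)|\B_1|$ to the closed unit ball, which is a contradiction.

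\emph{Step 3: Conclusion.} Translate and dilate so that \eqref{eq:scale} holds with $\eps_3$ in place of $\eps_2$, at a point $x_k$ with $\vPhi_k(x_k)=0$. By Step 2, a subsequence of the varifolds converges to zero or to a plane. So there is a constant projection $\Pi$ such that $\|P_k-\Pi\|_{L^n(B(x_k,3))}\to0$.

In the charts of Corollary \ref{cor:chart}, $P_k-\Pi$ solves an equation of the form \eqref{eq:Gauss2}, with $G$ close to the identity. The interior $W^{1,n}$ estimate for such equations \cite{Me} and the embedding $L^{n/2}\hookrightarrow W^{-1,n}$ give
\[
\|\nabla P_k\|_{L^n(\B_{c_1/2})}\leq C\Big(\|P_k-\Pi\|_{L^n(\B_{c_1})}+\|\vH_k\|_{L^n}+\|\vII_k\|^2_{L^n(\B_{c_1})}\Big).
\]
By Step 2, $\mu_k(B(x_k,3))\leq C$. So $B(x_k,2)$ is covered by the images of $\B_{c_1/2}$ under at most $C$ such charts. Summing and letting $k\to\infty$, we find $\eps_3\leq C\eps_3^2$, which is false for small $\eps_3$.
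\end{proof}

\section{Optimality}\label{sec:examples}

\subsection{The Lorentz exponent}

\begin{proof}[Proof of Proposition \ref{pr:counter}]
Let $\rho=|x|$. Take the graph of a radial function $u$ with $u'(\rho)=\tau\chi(\rho)(\log\rho)^{-1/2}$, where $\tau>0$ and $\chi$ is a smooth cut-off vanishing for $\rho\leq2$ and equal to $1$ for $\rho\geq3$. Then $|\vII|\leq C\tau\rho^{-1}(\log\rho)^{-1/2}\mathbf 1_{\rho\geq2}$. For every $q>2$, this has $L^{(n,q)}$ norm at most $C(q)\tau$. We take $\tau$ small.

The metric is $w^2d\rho^2+\rho^2g_{\s^{n-1}}$, with $w=\sqrt{1+u'^2}$. Let $f$ be a Lipschitz harmonic function. Let $\phi(\rho)$ be its coefficient along a spherical harmonic of degree $j\geq1$, with eigenvalue $\lambda=j(j+n-2)\geq n-1$. Then $\phi=O(\rho)$ and
\[
\big(\rho^{n-1}w^{-1}\phi'\big)'=\lambda w\rho^{n-3}\phi .
\]
If $\phi\not\equiv0$, we can normalize $\phi=\rho^j$ for $\rho\leq2$. The function $m=\rho\phi'/(w\phi)$ equals $j$ there, and solves
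\[
\rho m'=\lambda w-(n-2)m-wm^2 .
\]
The right-hand side is non-negative at $m=1$. So $m\geq1$ and $\phi>0$ for all $\rho>0$. Therefore, for $\rho\geq3$,
\[
\Big(\log\frac\phi\rho\Big)'\geq\frac{w-1}\rho\geq\frac{c\tau^2}{\rho\log\rho}.
\]
The last function is not integrable at infinity, which contradicts $\phi=O(\rho)$. So $f$ is radial, and hence constant.
\end{proof}

\subsection{The energy threshold}

\begin{proof}[Proof of the last assertion of Theorem \ref{th:threshold}]
Consider a hypersurface of revolution in $\R^{n+1}\subset\R^d$. Its profile $(\rho(s),\zeta(s))$ is parametrized by arc length, with tangent $(\cos\vartheta,\sin\vartheta)$. The principal curvatures are $\vartheta'$, once, and $\sin\vartheta/\rho$, with multiplicity $n-1$.

Fix a small $\beta>0$. Starting from the axis, follow the unit circle $\rho=\sin\vartheta$ while $\vartheta$ increases from $0$ to $\pi-\beta$. Then follow the catenary $\rho\sin\vartheta=\sin^2\beta$, along which $\vartheta'=-\sin\vartheta/\rho$, while $\vartheta$ decreases from $\pi-\beta$ to $0$. The profile is of class $C^{1,1}$, and $\rho(s)/s\to1$ at $0$ and at infinity. So $s\theta\mapsto(\rho(s)\theta,\zeta(s))$, $\theta\in\s^{n-1}$, is a weak immersion $\vPhi_\beta$ of $\R^n$. At almost every point, all the principal curvatures have the same absolute value. Hence
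\[
E(\vPhi_\beta)=2n^{n/2}|\s^{n-1}|\int_0^{\pi-\beta}\sin^{n-1}\vartheta\,d\vartheta<2\Theta_n .
\]
The neck of the catenary is a sphere of radius $\sin^2\beta$, and it bounds a compact region of diameter at least $1$. A compact subset of $\R^n$ has the same diameter as its boundary. So any $L$-bi-Lipschitz homeomorphism from this hypersurface onto $\R^n$ satisfies $L^{-1}\leq\pi L\sin^2\beta$. Thus $\mathcal D(\vPhi_\beta)\to+\infty$ as $\beta\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972).
\bibitem{BS} C. Bennett and R. Sharpley. \emph{Interpolation of operators}. Academic Press, 1988.
\bibitem{BZ} Y. Bi and J. Zhou. Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition. arXiv:2212.03043.
\bibitem{BB} J. Bourgain and H. Brezis. New estimates for elliptic equations and Hodge type systems. \emph{J. Eur. Math. Soc.} 9 (2007).
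\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu. $H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg--Landau equation. \emph{Publ. Math. IHÉS} 99 (2004).
\bibitem{Br} P. Breuning. Immersions with bounded second fundamental form. \emph{J. Geom. Anal.} 25 (2015).
\bibitem{CGHS} Y.-W.~B. Chen, J. Goodman, F. Hernandez and D. Spector. An atomic decomposition of one-dimensional metric currents without boundary. arXiv:2502.09871.
\bibitem{CL} S.-S. Chern and R.~K. Lashof. On the total curvature of immersed manifolds. \emph{Amer. J. Math.} 79 (1957).
\bibitem{DT} G. David and T. Toro. Reifenberg parameterizations for sets with holes. \emph{Mem. Amer. Math. Soc.} 215 (2012).
\bibitem{HK} J. Heinonen and S. Keith. Flat forms, bi-Lipschitz parametrizations, and smoothability of manifolds. \emph{Publ. Math. IHÉS} 113 (2011).
\bibitem{He} F. Hélein. \emph{Harmonic maps, conservation laws and moving frames}. Second edition, Cambridge University Press, 2002.
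\bibitem{HS} F. Hernandez and D. Spector. Fractional integration and optimal estimates for elliptic systems. arXiv:2008.05639.
\bibitem{Ka} T. Kato. \emph{Perturbation theory for linear operators}. Springer, 1966.
\bibitem{Lan} T. Lan. Regularity of critical immersions for scale-invariant curvature energies in even dimensions. arXiv:2609.39606.
\bibitem{La} J. Langer. A compactness theorem for surfaces with $L_p$-bounded second fundamental form. \emph{Math. Ann.} 270 (1985).
\bibitem{Lu} J. Luukkainen. On the relative Schoenflies theorem. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 18 (1993), 31--44.
\bibitem{MR1} D. Martino and T. Rivière. Construction of harmonic coordinates for weak immersions. arXiv:2510.10601.
\bibitem{MR2} D. Martino and T. Rivière. Weak immersions with second fundamental form in a critical Sobolev space. arXiv:2510.10594.
\bibitem{Me} N.~G. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
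\bibitem{MS} S. Müller and V. \v Sverák. On surfaces of finite total curvature. \emph{J. Differential Geom.} 42 (1995).
\bibitem{ON} R. O'Neil. Convolution operators and $L(p,q)$ spaces. \emph{Duke Math. J.} 30 (1963).
\bibitem{Pe} P. Petersen. \emph{Riemannian geometry}. Third edition, Springer, 2016.
\bibitem{Se} S. Semmes. Chord-arc surfaces with small constant, I and II. \emph{Adv. Math.} 85 and 88 (1991).
\bibitem{T94} T. Toro. Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds. \emph{J. Differential Geom.} 39 (1994).
\bibitem{T95} T. Toro. Geometric conditions and existence of bi-Lipschitz parameterizations. \emph{Duke Math. J.} 77 (1995).
\bibitem{TV} P. Tukia and J. Väisälä. Lipschitz and quasiconformal approximation and extension. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 6 (1981), 303--342.
\bibitem{Zh} J. Zhou. Sharp signature-weighted total-curvature bounds for complete minimal submanifolds. arXiv:2611.30857.
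\end{thebibliography}

\end{document}
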